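\documentclass{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb}
\usepackage{mathrsfs}
\usepackage[hmargin=3cm, vmargin=3cm]{geometry}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\g{\mathfrak{g}}
\newcommand\p{\mathfrak{p}}
\newcommand\cer{\mathfrak{c}}
\newcommand\Hi{\mathscr{H}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Gr{\operatorname{Gr}}

\begin{document}
\title{Finitely many higher Ceresa classes determine a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real mixed Hodge structure on the fundamental group of a curve $C$ of genus $g\geq 2$ defines a sequence of higher Ceresa classes, which involve neither a base point nor a lattice. We prove that the classes of degree at most $N(g)$ determine $C$, and its maps onto curves of genus $\geq 2$. In particular, $C$ is hyperelliptic if and only if those of odd degree vanish.
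\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a smooth projective curve over $\CC$, of genus $g\geq 2$, embedded in its Jacobian $J$. The curve is hyperelliptic exactly when $-C$ is a translate of $C$. The classical obstruction to this symmetry is the \emph{Ceresa class}, that is, the Abel--Jacobi invariant of $[C]-[-C]$. It has infinite order for a very general curve of genus $\geq 3$ \cite{Ce}.

Modulo torsion, this obstruction is incomplete: Beauville \cite{B} found a plane quartic whose Ceresa class is torsion. We now know non-hyperelliptic curves for which the cycle itself is torsion, modulo algebraic equivalence \cite{BS} or in the Chow group \cite{QZ,LS}. There is even a two-parameter family of quartics with torsion Ceresa class and generic Hodge group \cite{X}. So one would like to know which further invariants are needed to recognize hyperelliptic curves, and whether finitely many suffice.

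By the work of Harris and Pulte \cite{Ha,P}, the Ceresa class is twice the first extension class of the mixed Hodge structure on $\pi_1(C)$. The deeper nilpotent quotients of $\pi_1(C)$ provide \emph{higher Ceresa classes} $\cer_2(C),\cer_3(C),\dots$. They do not depend on a base point, and they are tensors on the real vector space $H_1(C,\R)$. The element $-1$ multiplies $\cer_n(C)$ by $(-1)^n$, so the odd classes of a hyperelliptic curve are zero.

We prove the converse, in every genus and with a uniform bound: if $\cer_n(C)=0$ for all odd $n\leq N(g)$, then $C$ is hyperelliptic. This is a special case of a Torelli theorem with real coefficients: the classes of degree $\leq N(g)$ determine the curve, and decide which linear maps on $H_1(C,\R)$ come from holomorphic maps. The reason is that the $\cer_n(C)$ encode the Taylor expansion, at the trivial bundle, of the $L^2$ metric on the spaces $H^0(C,K_C\otimes L)$ for $L\in\operatorname{Pic}^0(C)$. A map which preserves them gives an isometry between Hilbert spaces of forms, from which we recover first the period lattice, then the curve. The uniform bound comes from o-minimality. It is not effective; I do not know whether $\cer_3$ alone detects hyperelliptic curves.

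The pointed Torelli theorem of Hain and Pulte \cite{H1,P} starts from the integral structure, which already determines the curve; here the lattice has to be reconstructed. Wang \cite{W} proves a Hodge-theoretic anabelian theorem for the $\CC^*$-action on the whole pro-algebraic completion of $\pi_1$, whereas we use one nilpotent quotient. Questions of the same kind for some affine curves of genus $0$ and $1$ are studied in \cite{F}. The real mixed Hodge structure on $\pi_1$ is described by Goncharov's Hodge correlators \cite{G}; for closely related invariants see \cite{K,Ma}.

\section{The result}
Put $H=H_1(C,\R)$, and let $\theta\in\bigwedge^2H$ be the class dual to the intersection form. Choose $p\in C$, and let $\p$ be the real Malcev Lie algebra of $\pi_1(C,p)$. It is a Lie algebra in the category of projective limits of real mixed Hodge structures, functorial in $(C,p)$, and its weight filtration $W$ is the lower central series \cite{H1}. We write $F$ for the Hodge filtration of $\p_\CC$. Put $\g_n=\Gr^W_{-n}\p$ and $\g=\prod_{n\geq 1}\g_n$. Then $\g$ is the quotient of the completed free Lie algebra on $H$ by the closed ideal generated by $\theta$ \cite{L}.

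We recall Deligne's description of a real mixed Hodge structure $(E,W,F)$ \cite[Proposition 2.20]{CKS}. Let $F_0$ be the Hodge filtration of $\Gr^WE$. There is a unique pair $(s,\delta)$, where $s:\Gr^WE\to E$ is a real splitting of $W$ and $\delta$ is a real endomorphism of $\Gr^WE$ whose Hodge components have types $(a,b)$ with $a,b<0$, such that
\[F=s(e^{i\delta}F_0).\]
This pair is compatible with morphisms and tensor products. It is computed from $F$ and $\bar F$ by linear algebra, and is a real analytic, semi-algebraic function of $F$.

For $E=\p$ it follows that $s:\g\to\p$ is an isomorphism of Lie algebras, and that $\delta$ is a derivation of $\g$. We have $\delta=\sum_{n\geq2}\delta_n$, with $\delta_n(\g_k)\subset\g_{k+n}$. We define the \emph{$n$-th Ceresa class} by
\[\cer_n(C):=\delta_n \bmod \ad(\g_n).\]
It does not depend on $p$ (Lemma \ref{base} below). There is no real class of degree $1$; in that degree the integral structure gives the usual Ceresa class.

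Let $C'$ be a second curve, of genus $g'\geq2$; the objects attached to it carry a prime. We call a linear map $u:H\to H'$ \emph{admissible} if it is a surjective morphism of real Hodge structures and $\bigwedge^2u(\theta)\in\R\theta'$. Such a map extends to a homomorphism $u:\g\to\g'$. We say that $u$ \emph{preserves $\cer_n$} if
\[u\circ\delta_n-\delta'_n\circ u=\ad(x)\circ u\qquad\text{for some }x\in\g'_n.\]
This condition depends only on $\cer_n(C)$ and $\cer_n(C')$. When $u$ is bijective, it means that $u$ carries the first class to the second.

\begin{thm}
For each $g\geq 2$ there is an integer $N(g)$ with the following property. Let $C$ be a curve of genus $g$, and $C'$ a curve of genus $\geq 2$. A linear map $u:H_1(C,\R)\to H_1(C',\R)$ is induced by a non-constant holomorphic map $C\to C'$ if and only if it is admissible and preserves $\cer_n$ for $2\leq n\leq N(g)$.
\end{thm}

\begin{cor}
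Let $C$ be a curve of genus $g\geq2$.

\emph{a)} $C$ is hyperelliptic if and only if $\cer_n(C)=0$ for all odd $n$ with $3\leq n\leq N(g)$.

\emph{b)} $C$ is determined by the real Hodge structure $H$, the line $\R\theta$ and the classes $\cer_2(C),\dots,\cer_{N(g)}(C)$. The stabilizer of these data in $GL(H)$ is $\operatorname{Aut}(C)$.
\end{cor}
\noindent\textit{Proof} : Assertion b) is the case of the Theorem where $u$ is bijective, since $\operatorname{Aut}(C)$ acts faithfully on $H$. The map $u=-1$ satisfies $u\delta_n=(-1)^n\delta_nu$, and it comes from an automorphism exactly when $C$ is hyperelliptic. This gives a).\qed

\medskip
Thus each of the non-hyperelliptic curves mentioned in the introduction has a nonzero higher Ceresa class of odd degree. We will deduce the Theorem in \S\ref{bound} from the following statement.

\begin{prop}
Let $\varphi:\p\to\p'$ be a continuous homomorphism of real Lie algebras, inducing a surjection $u:H\to H'$. Assume that for some $\gamma\in\exp\p'_\CC$ the homomorphism $\varphi_1:=\Ad(\gamma)\circ\varphi$ satisfies $\varphi_1(F^k)\subset F'^k$ for all $k$. Then $u$ is induced by a holomorphic map $C\to C'$.
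\end{prop}

\section{The Hodge filtration}
For forms of type $(1,0)$ we put $\langle\alpha,\beta\rangle=i\int_C\alpha\wedge\bar\beta$. Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $H^0(C,K_C)$, and $(e_j,\bar e_j)$ the basis of $H_\CC$ dual to $(\omega_j,\bar\omega_j)$. Then $\theta$ is proportional to $\sum[e_j,\bar e_j]$, and $F_0^{-k}\g_\CC$ is the closed span of the brackets containing at most $k$ letters $e_j$.

We describe $F$ by a flat connection in the style of Chen; up to conventions it is the unpunctured form of the connection of \cite{DHS}. Put
\[Z=\sum\bar\omega_j\,\bar e_j,\qquad \Psi_1=\sum\omega_j\,e_j .\]
For $k\geq1$, let $\Psi_{k+1}$ be the unique $\partial$-exact $(1,0)$-form with values in $\g_{k+1}\otimes\CC$ such that $d\Psi_{k+1}=[Z,\Psi_k]$. It exists because $\int_C[Z,\Psi_k]=0$. For $k=1$ this is the relation $\theta=0$. For $k\geq2$ we have $\Psi_k=\partial f$, and $[Z,\partial f]=[Z,df]$ is exact. The form $\Psi=\sum\Psi_k$ has degree $1$ in the letters $e_j$, and $\Omega:=Z+\Psi$ satisfies $d\Omega=\frac12[\Omega,\Omega]$. So the connection $d-\Omega$ is flat, and its monodromy at $p$ defines a homomorphism $\rho:\p_\CC\to\g_\CC$.

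\begin{lem}\label{rho}
The map $\rho$ is an isomorphism, and $\rho(F)=F_0$.
\end{lem}
\noindent\textit{Proof} : It induces the identity on $H_\CC$, hence on $\Gr^W$, so it is bijective. By definition \cite{H1}, the Hodge filtration of the completed group algebra is dual to the filtration of homotopy invariant iterated integrals in which $F^k$ consists of those having at least $k$ forms of type $(1,0)$ in each term. In the monodromy $1+\int\Omega+\int\Omega\,\Omega+\cdots$, the part of degree $k$ in the $e_j$ has its coefficients in $F^k$. Hence $\rho(F^k)\subset F_0^k$ for all $k$. Modulo each $W_{-n}$ the two sides have the same dimension, so they are equal.\qed

\begin{lem}\label{base}
The classes $\cer_n(C)$ do not depend on $p$.
\end{lem}
\noindent\textit{Proof} : Let $\tilde\delta$ be the derivation attached to another base point, and identify the two Malcev algebras by a path. Since $\Omega$ does not involve the base point, Lemma \ref{rho} shows that the two Hodge filtrations differ by an inner automorphism of $\p_\CC$.

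Let $\mathfrak o_n$ be the space of derivations of degree $n$ of $\g$ modulo $\ad(\g_n)$; it is a Hodge structure of weight $-n$. In the pro-unipotent group with Lie algebra $\prod_{n\geq1}\mathfrak o_n\otimes\CC$ we obtain a relation
\[e^{a}e^{i\delta}=e^{i\tilde\delta}e^{b},\qquad\text{with $a$ real and }b\in F^0 .\]
Suppose that $a$ and $b$ vanish in degrees $<n$. Then $a_n+i\delta_n=i\tilde\delta_n+b_n$ in $\mathfrak o_n\otimes\CC$, hence $2i(\delta_n-\tilde\delta_n)=b_n-\bar b_n$. The Hodge types on the left have both entries negative, while the right side lies in $F^0+\bar F^0$. So both sides are zero. Since $F^0\cap\bar F^0=0$ we get $b_n=0$, then $a_n=0$, and we conclude by induction.\qed

\section{Twisted forms}\label{twisted}
In this section and the next we assume the hypotheses of the Proposition. We identify $\p_\CC$ with $\g_\CC$ and $\p'_\CC$ with $\g'_\CC$ by Lemma \ref{rho}; complex conjugation on cohomology always refers to the real structures $\p$ and $\p'$. Inner automorphisms act trivially on $H'$, so $u$ is a morphism of Hodge structures. Its transpose $u^*$ embeds the harmonic $1$-forms of $C'$ into those of $C$, preserving types and conjugation.

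Let $R=\CC[[z,w]]$, where $z=(z_1,\dots,z_{g'})$ and $w=(w_1,\dots,w_{g'})$. We extend complex conjugation to $R$ by $\bar z_j=w_j$. Consider the form $\zeta=\sum z_j\bar\omega'_j$ on $C'$; we denote $u^*\zeta$ also by $\zeta$. The following constructions apply to both curves, and we state them for $C$.

Let $\mathscr R$ be the local system of $R$-modules defined by the connection $d-(\zeta-\bar\zeta)$. Its conjugate is its inverse $\mathscr R^{-1}$. The Lie algebra $\p$ acts on the fiber $R$ through the character $\chi:H\to R$ given by the periods of $\zeta-\bar\zeta$. We have $\zeta=\sum\chi(\bar e_j)\,\bar\omega_j$, and the $\chi(\bar e_j)$ are linear forms in $z$.

Modulo each power of the maximal ideal of $R$, the local system $\mathscr R$ is unipotent; we compute cohomology there and pass to the limit. Recall that for a unipotent local system $L$ the maps $H^k(\p,L)\to H^k(C,L)$ are compatible with cup-products and conjugation, bijective for $k=1$ and injective for $k=2$. So a class in $H^1(C,\mathscr R)$ is given by a continuous cocycle $c:\p_\CC\to R$, that is, a linear map such that
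\[c([x,y])=\chi(x)c(y)-\chi(y)c(x).\]
The class of $c$ is represented by the form $c(\Omega)$, as one sees by applying the representation $\left(\begin{smallmatrix}\chi&c\\0&0\end{smallmatrix}\right)$ to $d-\Omega$. The same holds for $\mathscr R^{-1}$ and $-\chi$. For $\alpha,\beta\in H^1(C,\mathscr R)$ we put
\[(\alpha,\beta)=i\int_C\alpha\cup\bar\beta\ \in R .\]

Let $M$ be the $\CC[[z]]$-module of formal series $\psi=\sum\psi_mz^m$, whose coefficients are $C^\infty$ forms of type $(1,0)$, such that
\[\bar\partial\psi=\zeta\wedge\psi .\]
Since $\bar\zeta\wedge\psi=0$, such a series defines a class $[\psi]\in H^1(C,\mathscr R)$. For $\psi,\tilde\psi\in M$ we have
\begin{equation}\label{gram}
([\psi],[\tilde\psi])=\sum_{m,n}\langle\psi_m,\tilde\psi_n\rangle\,z^mw^n .
\end{equation}
We put $a_j(\psi)=\sum_m\langle\psi_m,\omega_j\rangle z^m$.

\begin{lem}\label{M}
\emph{a)} The map $\psi\mapsto(a_j(\psi))$ is a bijection of $M$ onto the set of $(a_j)\in\CC[[z]]^g$ such that $\sum a_j\chi(\bar e_j)=0$.

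\emph{b)} The classes $[\psi]$, for $\psi\in M$, are exactly the classes of the cocycles $c$ such that $c(F^0)=0$ and $c(F^{-1})\subset\CC[[z]]$.

\emph{c)} If $\psi\in M$ and $y$ is a cocycle for $-\chi$, then $i\int_C[\psi]\cup[y]=\sum a_j(\psi)\,y(\bar e_j)$.
\end{lem}
\noindent\textit{Proof} : The relation in a) is the equality $\int_C\zeta\wedge\psi=0$. The terms of lowest degree of an element of $M$ are holomorphic, so the map in a) is injective. If $c$ is as in b), then $c(\Omega)=c(\Psi)$ belongs to $M$.

Now let $(a_j)$ satisfy the relation in a). The formulas $c(e_j)=a_j$, $c(\bar e_j)=0$ define a cocycle on the free Lie algebra which kills $\theta$, hence a cocycle on $\g_\CC$. It vanishes on $F^0$, which is generated by the $\bar e_j$. The identity $c([\bar e_j,x])=\chi(\bar e_j)c(x)$ shows that $c(F^{-1})\subset\CC[[z]]$. Since $\Psi-\Psi_1$ is $\partial$-exact, we have $a_j(c(\Psi))=a_j$. This proves a) and b). Finally $\psi\wedge y(\Omega)=\psi\wedge y(Z)$, which gives c).\qed

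\begin{lem}\label{T}
There are maps $T:M'\to M$ and $T^*:M\to M'$ such that
\[([T\psi'],[T\tilde\psi'])=([\psi'],[\tilde\psi'])\qquad\text{and}\qquad([\psi],[T\psi'])=([T^*\psi],[\psi'])\]
for all $\psi',\tilde\psi'\in M'$ and $\psi\in M$.
\end{lem}
\noindent\textit{Proof} : The homomorphism $\varphi$ induces maps $\varphi^*:H^1(C',\mathscr R^{\pm1})\to H^1(C,\mathscr R^{\pm1})$, which commute with conjugation because $\varphi$ is real. The spaces $H^2(\p',\CC)$ and $H^2(\p,\CC)$ are identified with $\CC$ by integration, and $\varphi$ acts on them by a scalar $\kappa$. Compatibility with cup-products gives
\[(\varphi^*\alpha,\varphi^*\beta)=\kappa\,(\alpha,\beta).\]
In the same way $\langle u^*\omega'_1,u^*\omega'_1\rangle=\kappa$, so $\kappa>0$.

Composing a cocycle with $\Ad(\gamma)$ multiplies its class by $e^{\ell}$, where $\ell=\chi(\log\gamma)$ is a linear form in $(z,w)$. Therefore $\varphi_1^*=e^{\pm\ell}\varphi^*$ on $H^1(C',\mathscr R^{\pm1})$. Write $\ell+\bar\ell=\nu+\bar\nu$, where $\nu$ is a linear form in $z$ alone.

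Since $\varphi_1$ preserves the Hodge filtrations, Lemma \ref{M} b) provides for each $\psi'\in M'$ an element $T\psi'\in M$ such that
\[[T\psi']=\kappa^{-1/2}e^{-\nu}\varphi_1^*[\psi']=\kappa^{-1/2}e^{\ell-\nu}\varphi^*[\psi'] .\]
The conjugate of $\ell-\nu$ is $\nu-\ell$. This gives the first formula, and also
\begin{equation}\label{conj}
\overline{[T\psi']}=\kappa^{-1/2}e^{\nu}\,\varphi_1^*\overline{[\psi']}.
\end{equation}

Now let $\psi\in M$. Each $\varphi_1(\bar e_j)$ lies in $F'^0$, so it is a series of brackets of the $\bar e'_k$. By the cocycle identity there are series $b_k\in\CC[[z]]$ such that
\[\sum_j a_j(\psi)\,y(\varphi_1\bar e_j)=\sum_k b_k\,y(\bar e'_k)\]
for every cocycle $y$ of $\p'$ for $-\chi$. Taking $y=\chi$ gives $\sum b_kz_k=0$. By Lemma \ref{M} a), the $b_k$ define an element $\psi''$ of $M'$. By Lemma \ref{M} c),
\[\int_C[\psi]\cup\varphi_1^*\beta=\int_{C'}[\psi'']\cup\beta\qquad\text{for all }\beta\in H^1(C',\mathscr R^{-1}).\]
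In view of \eqref{conj}, the second formula holds with $T^*\psi=\kappa^{-1/2}e^{\nu}\psi''$.\qed

\section{Proof of the Proposition}
We now give numerical values to $z$, in $V:=\CC^{g'}$. Let $\Hi$ be the Hilbert space of square integrable $(1,0)$-forms on $C$, and put
\[E_z=\{\psi\in\Hi\ |\ \bar\partial\psi=\zeta\wedge\psi\}.\]
This is $H^0(C,K_C\otimes L_z)$, where $L_z$ is the line bundle of degree $0$ defined by $\bar\partial-\zeta$. Let $Q_z$ be the orthogonal projector of $\Hi$ onto $E_z$. Let $\Lambda\subset V$ be the discrete subgroup of those $z$ for which the periods of $\zeta-\bar\zeta$ on $C$ lie in $2\pi i\Z$, that is, for which $L_z$ is trivial. We define $\Hi'$, $E'_z$, $Q'_z$ and $\Lambda'$ likewise for $C'$. Note that $\Lambda'$ is the character group of the torus $J'=H'/H_1(C',\Z)$. We will use four elementary facts; the first three hold for both curves.

\smallskip
(i) \emph{Over $V\smallsetminus\Lambda$, the $E_z$ form a holomorphic subbundle of rank $g-1$ of the trivial bundle with fiber $\Hi$.} Indeed they are the kernels of a holomorphic family of surjective elliptic operators.

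\smallskip
(ii) \emph{For $\lambda\in\Lambda$ we have $E_{z+\lambda}=\varepsilon_\lambda E_z$}, where $\varepsilon_\lambda$ is the function $x\mapsto\exp\int_p^x(\zeta-\bar\zeta)$ formed with the parameter $\lambda$. This function has modulus $1$.

\smallskip
(iii) \emph{For small $z\neq0$, the space $E_z$ is spanned by the values of finitely many elements of $M$ which converge in $\Hi$. Moreover $Q_z$ has no limit at any point of $\Lambda$.}

To see this, fix a $2$-form $\mu$ of integral $1$. Let $S_z\psi$ be the $\partial$-exact form such that $\bar\partial S_z\psi=\zeta\wedge\psi-(\int\zeta\wedge\psi)\mu$. The operator $S_z$ is bounded on $\Hi$ and linear in $z$. Let $\zeta^\perp$ be the hyperplane of $H^0(C,K_C)$ defined by $\int\zeta\wedge\alpha=0$. For $\alpha\in\zeta^\perp$ and $z$ small, the series $\sum_kS_z^k\alpha$ lies in $E_z$. Comparing dimensions we get
\[E_z=(1-S_z)^{-1}\zeta^\perp .\]
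The forms $\chi(\bar e_j)\omega_k-\chi(\bar e_k)\omega_j$ span $\zeta^\perp$, which gives the first assertion. When $t\to0$, the space $E_{tz}$ tends to $\zeta^\perp$, which varies with the direction of $z$ because $\dim V\geq2$. Together with (ii), this gives the second assertion.

\smallskip
(iv) \emph{The spaces $E'_z$, for $z$ in any nonempty open subset of $V\smallsetminus\Lambda'$, span a dense subspace of $\Hi'$.} By analytic continuation, their closed span contains $E'_z$ for all $z\notin\Lambda'$. By (ii) it is stable under multiplication by the characters of $J'$, hence by all continuous functions on $C'\subset J'$. It contains a $C^\infty$ form with finitely many zeros, so it is equal to $\Hi'$.

\medskip
\noindent\emph{Step 1: an isometry.} We argue as in Calabi's rigidity theorem \cite{Ca}. By (iii) and (iv), the coefficients $\psi'_m$ of the elements of $M'$ span a dense subspace of $\Hi'$. By \eqref{gram} and Lemma \ref{T}, the vectors $(T\psi')_m$ have the same inner products as the $\psi'_m$. So there is a linear isometric embedding
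\[U:\Hi'\to\Hi\qquad\text{such that}\qquad U\psi'_m=(T\psi')_m .\]
The second formula of Lemma \ref{T} says that the adjoint $U^*$ satisfies $U^*\psi_m=(T^*\psi)_m$ for $\psi\in M$.

Thus $U$ maps convergent elements of $M'$ to convergent elements of $M$, and $U^*$ does the same in the other direction. By (iii) we have $UE'_z\subset E_z$ and $U^*E_z\subset E'_z$ for small $z\neq0$. These conditions are holomorphic in $z$, so by (i) they hold on the connected set $V^\circ:=V\smallsetminus(\Lambda\cup\Lambda')$. In other words,
\begin{equation}\label{inter}
Q_zU=UQ'_z\qquad\text{for all }z\in V^\circ .
\end{equation}

\noindent\emph{Step 2: the lattice.} From \eqref{inter} we get $Q'_z=U^*Q_zU$. The right side is continuous outside $\Lambda$, while by (iii) the left side has no limit at any point of $\Lambda'$. Hence $\Lambda'\subset\Lambda$. This means that $u$ maps $H_1(C,\Z)$ into $H_1(C',\Z)$, so that $u$ comes from a holomorphic homomorphism $J\to J'$. Let $f:C\to J'$ be its composite with the Abel--Jacobi map, and let $\iota:C'\hookrightarrow J'$ be the Abel--Jacobi map of $C'$. For $\lambda\in\Lambda'$, the functions $\varepsilon_\lambda$ and $\varepsilon'_\lambda$ are the pull-backs by $f$ and $\iota$ of the same character of $J'$.

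\medskip
\noindent\emph{Step 3: the curve.} This step is an analytic counterpart of the recovery of a curve from its Picard sheaves \cite{Mu}. Let $\mathscr A$ be the space of bounded operators $A:\Hi'\to\Hi$ such that $Q_zA=AQ'_z$ for all $z\in V^\circ$. It contains $U$. For $A\in\mathscr A$, the operator $A^*A$ preserves each $E'_z$. Its trace on $E'_z$ is a holomorphic function of $z$ with real values, hence a constant. So if $A$ vanishes on one $E'_z$, it vanishes on all of them, and $A=0$ by (iv). Therefore $\mathscr A$ is finite-dimensional.

By (ii), the commutative group $\Lambda'$ acts on $\mathscr A$ by $A\mapsto\varepsilon_\lambda A\,(\varepsilon'_\lambda)^{-1}$. Let $A\neq0$ be a common eigenvector. The action preserves operator norms, so the eigenvalue is a unitary character of $\Lambda'$, that is, evaluation at a point $t\in J'$. Thus the equality
\begin{equation}\label{spec}
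(h\circ f)\,A\psi=A\big((h\circ(\iota+t))\,\psi\big)\qquad(\psi\in\Hi')
\end{equation}
holds for every character $h$ of $J'$, and therefore for every continuous function $h$ on $J'$.

Suppose that the irreducible curves $f(C)$ and $\iota(C')+t$ are distinct. Then only finitely many points of $C'$ are mapped into $f(C)$ by $\iota+t$. If $\psi\in\Hi'$ vanishes near these points, we can choose $h$ equal to $0$ on $f(C)$ and to $1$ on the image of the support of $\psi$. Then \eqref{spec} gives $A\psi=0$. Such forms are dense in $\Hi'$, so $A=0$, a contradiction.

Hence $f(C)=\iota(C')+t$, and $\iota^{-1}\circ(f-t)$ is a holomorphic map $C\to C'$ which induces $u$.\qed

\section{Proof of the Theorem}\label{bound}
A non-constant holomorphic map induces an admissible map on homology. This map preserves all the $\cer_n$, by the functoriality of $\delta$ and Lemma \ref{base}.

Conversely, let $u$ be admissible, and assume first that it preserves \emph{all} the $\cer_n$. Then $u\delta=(\delta'+\ad x)u$ for some $x\in\g'$. The inner derivations form an ideal, so the Campbell--Hausdorff formula provides $\gamma\in\exp\g'_\CC$ such that
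\[\Ad(\gamma)\,u\,e^{i\delta}=e^{i\delta'}u .\]
Since $u(F_0)\subset F'_0$, the homomorphism $\varphi=s'us^{-1}$ satisfies the hypotheses of the Proposition. So $u$ is induced by a holomorphic map.

It remains to find $N(g)$ such that an admissible map which preserves $\cer_n$ for $n\leq N(g)$ preserves all the $\cer_n$. We use the o-minimal structure $\R_{\mathrm{an},\exp}$, in which every definable set is a finite union of connected, definable, real analytic submanifolds \cite{DM}. The following noetherianity argument is well known, and goes back to Tougeron.

\begin{lem}\label{noeth}
Let $Y\subset\R^m$ be definable, and let $(h_i)$ be a family of definable functions, each real analytic in a neighborhood of $Y$. Finitely many of the $h_i$ have the same common zeros in $Y$ as the whole family.
\end{lem}
\noindent\textit{Proof} : We use induction on $\dim Y$, and may assume that $Y$ is a connected analytic submanifold. If all the $h_i$ vanish on $Y$, there is nothing to prove. Otherwise one of them cuts out a definable subset of smaller dimension, to which the induction hypothesis applies.\qed

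\medskip
Let $S$ be the moduli space of pointed curves of genus $g$ with a level $3$ structure, and $\bar S$ a smooth compactification with normal crossing boundary. For each $n$, the Lie algebras $\p/W_{-n}$ form an admissible variation of mixed Hodge structure on $S$ \cite{H2}. Its local monodromies are unipotent, because they are unipotent on $H$. Admissibility implies that the Hodge bundles extend to subbundles of Deligne's canonical extension \cite{Ka}. So on a polydisc where the boundary is $t_1\cdots t_r=0$, the Hodge filtration is given in a flat frame by
\[F(t)=\exp\Big(\sum_{j\leq r}\frac{\log t_j}{2\pi i}\,N_j\Big)\,\Phi(t),\]
where the $N_j$ are nilpotent and $\Phi$ is a holomorphic map from the whole polydisc to a flag variety.

Cover $\bar S$ by finitely many polydiscs, each relatively compact in one of the above, and cover their intersections with $S$ by angular sectors. We obtain a finite covering of $S$ by simply connected semi-algebraic charts $B$, \emph{independent of $n$}. On each of them $F(t)$ is definable, as in \cite{BBKT}. Trivialize the local system $\p$ over $B$. Then $H$, $\theta$ and $\g$ become constant, while the Hodge structure of $H$ and each $\delta_n$ are definable real analytic functions on $B$.

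Fix $g'$ with $2\leq g'\leq g$, a chart $B$ in genus $g$ and a chart $B'$ in genus $g'$. Let $Y$ be the definable set of triples $(b,b',u)$, where $b\in B$, $b'\in B'$, and $u:H\to H'$ is admissible for the corresponding curves. The map $u$ preserves $\cer_n$ if and only if the restriction of $u\delta_n-\delta'_nu$ to $H$ lies in the image of the linear map
\[\g'_n\to\operatorname{Hom}(H,\g'_{n+1}),\qquad x\mapsto\ad(x)\circ u .\]
Since $u$ is surjective, the kernel of this map does not depend on $u$, so its rank is constant on $Y$. Hence the condition is the vanishing of certain minors. These are polynomials in the entries of $u$, $\delta_n(b)$ and $\delta'_n(b')$, so they are definable and real analytic. By Lemma \ref{noeth}, the conditions for finitely many $n$ imply all the others on $Y$. There are only finitely many choices of $g'$, $B$ and $B'$, hence the Theorem.\qed

\end{document}
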